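\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bB}{\mathbf B}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bp}{\mathbf p}
\newcommand{\ba}{\mathbf a}
\newcommand{\be}{\mathbf e}
\newcommand{\bh}{\mathbf h}
\newcommand{\fh}{\mathfrak h}
\newcommand{\err}{\mathcal E}
\newcommand{\II}{\mathrm{II}}
\newcommand{\sing}{\mathrm{Sing}_b}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\spt}{spt}
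\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

\title[Boundary regularity for stationary varifolds]{An Allard-type boundary regularity theorem for stationary integral varifolds with arbitrary multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be an integral $m$-varifold in $\R^{m+n}$ which is stationary away from a smooth $(m-1)$-dimensional submanifold $\Gamma$ and has density at least $\frac Q2$ along $\Gamma$. We prove that, near any point of $\Gamma$ with density below $\frac Q2+\eps$ and outside a closed subset of $\Gamma$ of Hausdorff dimension at most $m-2$, the varifold is locally a finite sum of smooth minimal submanifolds which leave $\Gamma$ in distinct directions. The bound $m-2$ is attained. This extends Allard's boundary theorem to every multiplicity, dimension and codimension, with no minimizing or stability hypothesis. As a corollary, for any integral varifold which is stationary away from $\Gamma$, the regular boundary points are the continuity points of the density on $\Gamma$, up to a set of dimension at most $m-2$.
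\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $V$ be an integral $m$-varifold whose first variation vanishes away from a smooth submanifold $\Gamma$ of dimension $m-1$. This paper is about the structure of $V$ at $\Gamma$ when several sheets are attached to it. The number of sheets at $q\in\Gamma$ is measured by twice the density
\[
\Theta(V,q):=\lim_{r\downarrow0}\frac{\|V\|(B_r(q))}{\omega_mr^m}.
\]
Allard \cite{AllB} proved that $V$ is a smooth manifold with boundary near every point of $\Gamma$ where the density is close to $\frac12$. His theorem needs only stationarity, and it holds in all dimensions and codimensions. The analogous problem for $Q$ sheets, with density close to $\frac Q2$, goes back to Allard's thesis and was posed again by White \cite[Problem 4.19]{Bro}; see the introduction of \cite{DNS}.

So far it has been solved for area-minimizing integral currents $T$ with $\partial T=Q\cur\Gamma$. In codimension one it reduces to the theorem of Hardt and Simon \cite{HS}. In higher codimension De Lellis, Nardulli and Steinbr\"uchel \cite{DNS} proved full regularity for $m=2$. Fleschler \cite{F} and Fleschler and Resende \cite{FR} then treated all $m$, proving uniqueness of tangent cones and $(m-3)$-rectifiability of the singular set. These proofs compare $T$ with competitors at several stages. A stationary varifold has no such comparison property, and its sheets may cross, form junctions, or be joined by small catenoidal necks. We solve the problem under stationarity alone.

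\begin{assumption}\label{a:main}
$m\ge2$, $n\ge1$, $U\subset\R^{m+n}$ is open and $\Gamma\subset U$ is a relatively closed $C^\infty$ submanifold of dimension $m-1$ without boundary. $V$ is an integral $m$-varifold in $U$ which is stationary in $U\setminus\Gamma$.
\end{assumption}

The notion of regularity is the unoriented version of the one in \cite{DNS}.

\begin{definition}\label{d:reg}
A point $q\in\Gamma$ is a \emph{regular boundary point} if, in a neighborhood of $q$, $V$ is a finite (possibly empty) sum $\sum_jk_j|\Lambda_j|$, where
\begin{itemize}
\item[(a)] the $k_j$ are positive integers and the $\Lambda_j$ are smooth minimal submanifolds with boundary $\Gamma$;
\item[(b)] the $\Lambda_j$ are disjoint away from $\Gamma$, and their inward conormals are distinct at each point of $\Gamma$.
\end{itemize}
The other points of $\Gamma$ form the relatively closed set $\sing(V)$.
\end{definition}

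An \emph{open book with $Q$ sheets} is a varifold $\sum_jQ_j|H_j|$, where the \emph{pages} $H_j$ are distinct $m$-dimensional half-planes with a common boundary and the positive integers $Q_j$ add up to $Q$. Dimension always means Hausdorff dimension.

\begin{theorem}\label{t:main}
For every integer $Q\ge1$ there is $\eps=\eps(m,n,Q)>0$ with the following property. Let $V$ and $\Gamma$ be as in Assumption \ref{a:main}, with $\Theta(V,\cdot)\ge\frac Q2$ on $\Gamma$. Every $p\in\Gamma$ with $\Theta(V,p)<\frac Q2+\eps$ has a neighborhood $U'$ such that
\begin{itemize}
\item[(a)] at each point of $\Gamma\cap U'$ the tangent cone is unique and is an open book with $Q$ sheets;
\item[(b)] $\dim(\sing(V)\cap U')\le m-2$.
\end{itemize}
\end{theorem}

\begin{remark}\label{r:sharp}
The bound in (b) is optimal. In $\{|x_1|<1\}\subset\R^{m+1}$, add the half-plane $\{x_m>0,\,x_{m+1}=0\}$ to the half-helicoid $\{x_m>0,\,x_{m+1}=x_m\tan x_1\}$. The density is $1$ along $\Gamma=\{x_m=x_{m+1}=0\}$, and $\sing(V)=\Gamma\cap\{x_1=0\}$. Thus the stronger conclusions of \cite{DNS,FR} do depend on minimality.

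The lower bound on the density cannot be dropped. If $V$ is a plane in $\R^3$ and the curve $\Gamma$ meets it in a Cantor set of positive length, all points of that set are singular.
\end{remark}

For currents the lower bound is automatic, and we obtain the following answer to the problem of Allard and White.

\begin{theorem}\label{t:currents}
Let $T$ be an integral current in $U$ with $\partial T=Q\cur\Gamma$, whose varifold $V$ satisfies Assumption \ref{a:main}. Then the singular boundary points with density below $\frac Q2+\eps$ form a set of dimension at most $m-2$.
\end{theorem}

Theorem \ref{t:main} also has a consequence in which nothing is assumed about the density.

\begin{theorem}\label{t:general}
Under Assumption \ref{a:main}, the set of continuity points of $\Theta(V,\cdot)|_\Gamma$ is open and dense in $\Gamma$. It contains all regular boundary points, and its singular points form a set of dimension at most $m-2$.
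\end{theorem}

In particular regular boundary points are dense. For area-minimizing currents density was proved in \cite{DDHM,NR,FR}.

The interior theory of stationary integral varifolds has advanced quickly; see \cite{BDD,BDF,HSp,KMW}. Two recent preprints of OpenAI show that the interior singular set is $\cH^m$-null \cite{O1} and has dimension at most $m-1$ \cite{O2}. Such a bound gives no information at $\Gamma$, which itself has dimension $m-1$. We do not use these regularity theorems. We do rely on two interior estimates of \cite{O1} which compare area with tilt. They are stated in Theorem \ref{t:import}, and all other results that we quote are classical.

\section{Outline of the proof}

In Section \ref{s:cones} the monotonicity formula and a maximum principle confine $V$ to thin wedges around the pages of a tangent cone. As in \cite{DNS,F}, this splits $V$ into simpler pieces and reduces the problem to \emph{flat} points, where the cone has only one page.

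We do not obtain a polynomial rate of convergence to the cone at every flat point. Section \ref{s:decay} gives one outside a set of dimension $m-2$. The proof integrates the monotonicity formula along $\Gamma$, as in Simon's work \cite{Sim}, and ends with a counting argument in the spirit of \cite{CN}.

At a flat point with a polynomial rate we compare $V$, at each scale, with a classical minimal surface bounded by $\Gamma$ from which $V$ has almost zero average displacement (Section \ref{s:ref}). The use of fitted minimal surfaces for stationary varifolds comes from \cite{BDF} and was developed in \cite{O1,O2}. We do not glue these surfaces into a center manifold.

Section \ref{s:freq} studies a version of Almgren's frequency \cite{Alm}. Its ingredients, including the weighted area excess, follow \cite{O1,O2}. Its adaptation to the boundary follows \cite{DDHM}, and we sum its jumps as in \cite{DNS}. The main difficulty is that the sheets might touch to infinite order, so that no initial bound on the frequency is available. We change the comparison surface after steps whose relative length is a negative power of the logarithm of the initial height. All losses are then powers of that logarithm, and all errors are smaller than any such power. It follows that the frequency has a finite limit $N>1$.

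Finally, suppose that $m$ nearby points in general position have almost the same frequency. Then the displacement depends essentially on the distance from $\Gamma$ alone, and two first variation identities force $N=1$. This contradiction yields the dimension bound (Section \ref{s:end}).

\section{Tangent cones and first decomposition}\label{s:cones}

Integrals with no indicated measure are taken with respect to $\|V\|$. We write $P=P(x)$ for the orthogonal projection onto the tangent plane of $V$, $P^\perp=\mathrm{Id}-P$ and $\dv_VX=\tr(P\,DX)$. The image of $V$ under $x\mapsto(x-q)/r$ is $V_{q,r}$. For $x$ near $\Gamma$, let $y(x)$ be the nearest point of $\Gamma$, and put
\[
d(x):=|x-y(x)|,\qquad\vartheta(x):=\frac{x-y(x)}{d(x)}.
\]

We use the following facts from \cite[Section 3]{AllB}. The first variation $\delta V$ is a vector measure concentrated on $\Gamma$ and normal to it. Hence
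\begin{equation}\label{e:tangent}
\int\dv_VX=0\qquad\text{if $X\in C^1_c(U)$ is tangent to $\Gamma$ along $\Gamma$.}
\end{equation}
Locally $\|V\|(B_r(x))\le Cr^m$ and $\|\delta V\|(B_r(x))\le Cr^{m-1}$. For $q\in\Gamma$ and a locally uniform constant $C$, which vanishes with the curvature of $\Gamma$, the function
\[
W(q,r):=r^{-m}\|V\|(B_r(q))-\omega_m\Theta(V,q)+Cr
\]
tends to $0$ as $r\downarrow0$ and satisfies
\begin{equation}\label{e:mono}
W(q,r)-W(q,s)\ge\int_{B_r(q)\setminus B_s(q)}\frac{|P^\perp(x-q)|^2}{|x-q|^{m+2}}.
\end{equation}
In particular the density is upper semicontinuous on $\Gamma$.

Suppose that $\Gamma_k$ converges smoothly to an $(m-1)$-plane $L$ and that $V_k$ has locally bounded mass. By \cite{All} and the bounds above, a subsequence converges to an integral varifold which is stationary away from $L$ and has no mass on $L$. The supports converge away from $L$, and boundary densities are upper semicontinuous along the sequence.

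We will use the maximum principle in this form. Let $\Omega\Subset U$ be open and let $F$ be continuous on $\overline\Omega$, with $F\le c$ at the points of $\spt V$ on $\partial\Omega$ and on $\Gamma$. If $F$ is $C^2$ with $\dv_V\nabla F>0$ on $\Omega\cap\{F>c\}$, then $F\le c$ on $\spt V\cap\Omega$. To see this, test with $(F-c')_+^2\nabla F$ for $c'>c$.

\begin{theorem}[Decomposition]\label{t:dec}
There is $\eps(m,n,Q)>0$ such that, under the hypotheses of Theorem \ref{t:main}, $V$ has a unique tangent cone at $p$, which is an open book $\sum_jQ_j|H_j|$ with $Q$ sheets. Let $\nu_j$ be the inward conormal of $H_j$. For every small $\theta>0$ there is a ball around $p$ in which $V=\sum_jV_j$, where $V_j$ satisfies Assumption \ref{a:main}, has density $\frac{Q_j}2$ at every point of $\Gamma$, and
\[
\angle(\vartheta(x),\nu_j)<\theta\qquad\text{for all }x\in\spt V_j\setminus\Gamma.
\]
\end{theorem}

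We call $p$ \emph{flat} if its tangent cone has a single page. Sections \ref{s:decay}--\ref{s:end} prove the next statement.

\begin{theorem}\label{t:flat}
Let $V$ satisfy Assumption \ref{a:main} with $\Theta(V,\cdot)\equiv\frac Q2$ on $\Gamma$. Then the singular flat points form a set of dimension at most $m-2$.
\end{theorem}

\subsection{Open books and wedges}

\begin{lemma}\label{l:book}
Let $\mathbf C$ be an integral varifold in $\R^{m+n}$ which is stationary away from a linear $(m-1)$-plane $L$. It is an open book with boundary $L$ in each of the following cases:
\begin{itemize}
\item[(a)] for some $a>0$, $\Theta(\mathbf C,\cdot)\ge a$ on $L$ and $\|\mathbf C\|(B_R)\le a\omega_mR^m$ for all $R$;
\item[(b)] $\mathbf C$ is a nonzero cone supported in $\{\dist(x,L)\le2\,x\cdot\nu\}$ for a unit vector $\nu\perp L$.
\end{itemize}
\end{lemma}

\begin{proof}
We show that the tangent plane is $L+\R x$ at almost every $x$. In case (a), \eqref{e:mono} gives $P^\perp(x-q)=0$ almost everywhere for each $q\in L$, which is the claim.

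Case (b) goes back to \cite{AllB}. Put $t=x\cdot\nu$ and $u=x\cdot v$ with $v\perp L$, and test with $\varphi(|x|)\frac ut(t\nabla u-u\nabla t)$. This field is $O(\dist(x,L))$ on the support, so it can be cut off near $L$. Since $Px=x$, we obtain $\int\varphi\,t^2|P\nabla(u/t)|^2\,d\|\mathbf C\|=0$. As $v$ varies, the vectors $\nabla(u/t)$ span $(L+\R x)^\perp$, and the claim follows.

Testing with $\varphi(x)v$, $v\in L$, and with $\varphi(x)x$ now shows that $\mathbf C$ is invariant under translations along $L$ and under dilations. Its support is a union of half-planes of locally finite measure, and the constancy theorem completes the proof.
\end{proof}

By \eqref{e:mono} and part (a), if $\Theta(V,\cdot)\equiv\frac Q2$ on $\Gamma$, then
\begin{equation}\label{e:uniform}
\text{every limit of $V_{q_k,r_k}$, with $\Gamma\ni q_k\to q\in\Gamma$ and $r_k\to0$, is an open book with $Q$ sheets.}
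\end{equation}

\begin{lemma}\label{l:wedge}
Let $V_k,\Gamma_k$ satisfy Assumption \ref{a:main} in domains exhausting $\R^{m+n}$, with $\Theta(V_k,\cdot)\ge\frac Q2$ on $\Gamma_k$. Suppose that $\Gamma_k\to L$ smoothly and that $V_k$ converges to an open book $\mathbf C$ with $Q$ sheets and conormals $\nu_j$. For every $\theta>0$ and large $k$, each $x\in B_1\cap\spt V_k\setminus\Gamma_k$ satisfies $\angle(\vartheta(x),\nu_j)<\theta$ for some $j$.
\end{lemma}

\begin{proof}
We may assume that $4\theta$ is less than $1$ and less than all angles between pages. We drop the index $k$ and call $x\in\spt V\setminus\Gamma$ \emph{stray} if $\angle(\vartheta(x),\nu_j)\ge\theta$ for all $j$. Suppose that, along a subsequence, there is a stray point $x_0\in B_1$. Choose $\eta=\eta_k\to0$ which bounds, in $B_5$, the $C^2$ distance of $\Gamma$ from $L$, the distance of points of $\spt V$ from $\spt\mathbf C$, and the value of $d$ at stray points.

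Let $x_1$ maximize $d(x)-\eta|x-x_0|^2$ among the stray points of $\overline B_4$. Put $r=d(x_1)$ and $q=y(x_1)$. Then $\eta|x_1-x_0|^2\le r\le\eta$, and maximality gives
\begin{equation}\label{e:stray}
d(x)\le2r+2\eta|x-x_1|^2\le3r+4\eta|x-q|^2\qquad\text{for every stray }x\in\overline B_4.
\end{equation}
Let $\xi(x)$ be the component of $x-q$ normal to $T_q\Gamma$. In $B_1(q)$ we have $|\xi-(x-y(x))|\le C_1\eta|x-q|^2$, for some $C_1\ge4$. Define
\begin{align*}
\Omega_j&:=\{x\in B_1(q):\ d(x)>4r+C_1\eta|x-q|^2,\ \angle(\vartheta(x),\nu_j)<2\theta\},\\
F_j&:=\cos(\theta/2)|\xi|-\xi\cdot\nu_j+\sqrt\eta\,\big((m+1)|\xi|^2-|x-q|^2\big).
\end{align*}
The first two terms of $F_j$ form a convex function, smooth in $\Omega_j$. The trace of $D^2|\xi|^2$ on any $m$-plane is at least $2$. Hence $\dv_V\nabla F_j\ge2\sqrt\eta$.

Consider $x\in\spt V\cap\partial\Omega_j$. By \eqref{e:stray}, $\angle(\vartheta(x),\nu_j)\ne2\theta$. If $|x-q|=1$, then $\xi$ is $O(\eta)$-close to a nonnegative multiple of $\nu_j$, and for large $k$
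\[
F_j\le-(1-\cos(\theta/2))|\xi|+C\eta+\sqrt\eta\,((m+1)|\xi|-1)<0.
\]
In the remaining case $|\xi|\le4r+2C_1\eta|x-q|^2$, so $F_j\le3|\xi|-\sqrt\eta|x-q|^2\le12r$. The maximum principle gives $F_j\le12r$ on $\spt V\cap\Omega_j$.

By \eqref{e:mono} and Lemma \ref{l:book}(a), a subsequence of $V_{q,r}$ converges to an open book. It contains the unit vector $v=\lim\vartheta(x_1)$, and therefore $Kv$ for each $K>5$. Points of $\spt V$ whose rescalings approach $Kv$ are not stray, by \eqref{e:stray}, so they lie in some $\Omega_j$. Dividing $F_j\le12r$ by $r$, we obtain
\[
K(\cos(\theta/2)-\cos\theta)\le K(\cos(\theta/2)-v\cdot\nu_j)\le12.
\]
This is false for large $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dec}]
We first show that, for small $\eps$, all tangent cones at $p$ are open books with $Q$ sheets. Otherwise there are cones $\mathbf C_k$ which are not such books, with density at least $\frac Q2$ on $L$ and $\Theta(\mathbf C_k,0)\to\frac Q2$. By Lemma \ref{l:book}(a) they subconverge to a book with $Q$ sheets. By Lemma \ref{l:wedge}, for large $k$ the cone $\mathbf C_k$ splits into cones supported in thin wedges. By Lemma \ref{l:book}(b) it is an open book, necessarily with $Q$ sheets. This is a contradiction.

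Now apply Lemma \ref{l:wedge} to a sequence $V_{p,r_k}$ converging to a tangent cone. In a ball around $p$ the wedges split $V$ into pieces $V_j$, each stationary away from $\Gamma$, with $\Theta(V_j,p)=\frac{Q_j}2$. Since $\theta$ is arbitrary, the tangent cone is unique. By Lemma \ref{l:book}(b), $2\Theta(V_j,\cdot)$ is integer valued on $\Gamma$, so by upper semicontinuity it is at most $Q_j$ near $p$. The sum over $j$ is at least $Q$, hence equality holds for every $j$.
\end{proof}

\subsection{From Theorem \ref{t:flat} to the results of the introduction}

\begin{proof}[Proof of Theorem \ref{t:main}]
The set $\{\Theta<\frac Q2+\eps\}$ is open in $\Gamma$. Theorem \ref{t:dec} gives (a) and lets us assume $\Theta\equiv\frac Q2$ on $\Gamma$. We prove (b) by induction on $Q$. Near a point which is not flat, $V=\sum_jV_j$ with all $Q_j<Q$. The wedges are disjoint, so there $\sing(V)\subset\bigcup_j\sing(V_j)$. Countably many such neighborhoods cover the points which are not flat, and Theorem \ref{t:flat} handles the flat ones.
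\end{proof}

\begin{proof}[Proof of Theorem \ref{t:currents}]
It suffices to check that $\Theta\ge\frac Q2$ on $\Gamma$. A blow-up $T_0$ of $T$ at $q\in\Gamma$ has boundary $Q\cur L$, where $L=T_q\Gamma$. The map $(x',\xi)\mapsto(x',|\xi|)$ from $L\times L^\perp$ to $L\times[0,\infty)$ is $1$-Lipschitz and preserves the norm. By the constancy theorem it sends $T_0$ to $Q$ times the half-space. Hence $\omega_m\Theta(V,q)\ge\|T_0\|(B_1)\ge\frac Q2\omega_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}]
The density is locally constant at regular points. Its continuity points are dense, by upper semicontinuity and Baire's theorem. At such a point Lemma \ref{l:book}(a) applies to every nonzero tangent cone, so $2\Theta$ is an integer.

Let $p$ be a continuity point, with density $\frac Q2$. All nearby continuity points have the same density, and upper semicontinuity gives $\Theta\ge\frac Q2$ near $p$. If $Q\ge1$, we apply Theorem \ref{t:main}. If $Q=0$, then $V$ vanishes near $p$. Indeed, for $x\in\spt V\setminus\Gamma$ the ball $B_{2d(x)}(y(x))$ has mass ratio at least $2^{-m}$. If such points accumulated at $p$, \eqref{e:mono} would give $\Theta(V,p)\ge2^{-m}$.
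\end{proof}

\section{Decay towards the cone}\label{s:decay}

From now on $\Theta(V,\cdot)\equiv\frac Q2$ on $\Gamma$. We work in a compact part of $U$ and at small radii. A flat point $q$, with tangent cone contained in the $m$-plane $\pi_q$, is called \emph{fast} if there is $\delta>0$ such that
\begin{equation}\label{e:fast}
\dist(x-q,\pi_q)\le|x-q|^{1+\delta}\qquad\text{for all $x\in\spt V$ near $q$.}
\end{equation}

\begin{theorem}\label{t:decay}
The flat points which are not fast form a set of dimension at most $m-2$.
\end{theorem}

Let $P_\Gamma(x)$ be the orthogonal projection onto $T_{y(x)}\Gamma+\R\vartheta(x)$, and put $e_\Gamma:=\frac12|P-P_\Gamma|^2=\tr(P^\perp P_\Gamma)$. This tilt vanishes on open books, whatever the angles between their pages.

\subsection{The tilt controls the mass ratio}
The following lemma is an abstract form of the argument behind \cite[Lemma 2.5]{O1}.

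\begin{lemma}\label{l:integer}
Let $\lambda$ be a finite measure on $B_2\subset\R^m$ and $\eta>0$. Suppose that $|\int\dv Y\,d\lambda|\le\eta\|Y\|_{C^1}$ for all $Y\in C^1_c(B_2)$, and that $\lambda$ is within $\eta$, in total variation, of an integer valued function $g\in L^1(B_2)$. Then there is an integer $k$ such that
\[
\Big|\int\varphi\,d\lambda-k\int\varphi\,dx\Big|\le C\eta\|\varphi\|_{C^1}\qquad\text{for all }\varphi\in C^1_c(B_1).
\]
\end{lemma}

\begin{proof}
Write $\nabla\lambda=\dv F+f$, where $F$ and $f$ are measures of mass at most $C\eta$. After mollifying and shrinking the ball slightly, we may assume that $\lambda,F,f$ are smooth and $\|\lambda-g\|_{L^1}\le2\eta$. Let $\chi$ be a cut-off equal to $1$ on $B_{3/2}$, and put $v=\Delta^{-1}\dv(\dv(\chi F)+\chi f)$. By the Calder\'on--Zygmund theorem, $v$ has weak $L^1$ norm at most $C\eta$ in $B_2$. By duality and the Schauder estimates, $|\int v\varphi\,dx|\le C\eta\|\varphi\|_{C^1}$ for $\varphi\in C_c^1(B_2)$.

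The function $\lambda-v$ is harmonic in $B_{3/2}$, and its gradient is $O(\eta)$ in the dual of $C^2_c$. So it is within $C\eta$ of a constant $c$ on $B_1$. There is a point of $B_1$ at which $|v|+|\lambda-g|\le C\eta$. Hence $c$ is within $C\eta$ of an integer.
\end{proof}

\begin{lemma}\label{l:Wtilt}
For $q\in\Gamma$ and small $r$, $W(q,r)\le Cr^{-m}\int_{B_{4r}(q)}e_\Gamma+Cr$.
\end{lemma}

\begin{proof}
Let $\Phi(x)\in\R^{m-1}\times[0,\infty)$ consist of the projection of $y(x)-q$ onto $T_q\Gamma$ and of $d(x)$. In $B_{4r}(q)$ the gradients $\nabla\Phi^i$ span the range of $P_\Gamma$ and are orthonormal up to $O(r)$. Moreover $D^2\Phi^i=O(1)$ for $i<m$, and $D^2d=d^{-1}(\mathrm{Id}-P_\Gamma)+O(1)$. Therefore
\[
\dv_V\Big(\sum_iY^i(\Phi)\nabla\Phi^i\Big)=(\dv Y)(\Phi)+O\big((e_\Gamma+r)(|DY|+|Y|/d)\big).
\]
The tangential Jacobian of $\Phi$ on $V$ is $1+O(e_\Gamma+r)$.

Let $B$ be a ball of the half-space whose radius $l$ is one tenth of the distance of its center from the boundary, and which meets $B_{2r}$. By stationarity and the area formula, $\Phi_\#\|V\|$, rescaled by $l$, satisfies Lemma \ref{l:integer} with
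\[
\eta=Cl^{-m}\int_{\Phi^{-1}(2B)}e_\Gamma+Cr.
\]
By \eqref{e:uniform}, for small $r$ this number is small and the integer is $Q$.

Take a smooth nonincreasing $\varphi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Sum over a Whitney partition of unity, and use $|\Phi(x)|=(1+O(r))|x-q|$:
\[
\int\varphi(|x-q|/r)-\frac Q2\int_{\R^m}\varphi(|u|/r)\,du\le C\int_{B_{4r}(q)}e_\Gamma+Cr^{m+1}.
\]
By the monotonicity of $W$, the left side is at least $r^m(W(q,r)-Cr)$.
\end{proof}

\begin{lemma}\label{l:drop}
For every small $\theta>0$ there are $\beta\in(0,\frac12)$ and $r_0>0$ with the following property. Let $p\in\Gamma$, $r\le r_0$, $w\ge\sqrt r$, and suppose that $W(\cdot,10r)\le w$ on $\Gamma\cap B_{10r}(p)$. Then
\[
Z:=\{q\in\Gamma\cap B_{2r}(p):\ W(q,\theta r)>(1-\beta)w\}
\]
lies within distance $\theta r$ of an affine $(m-2)$-plane.
\end{lemma}

\begin{proof}
Otherwise there are $q_0,\dots,q_{m-1}\in Z$, each at distance at least $\theta r$ from the affine span of the preceding ones. Let $x\in B_{4r}(q_0)$.

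If $d(x)\ge\theta r$, the vectors $(x-q_i)/r$ are $O(r)$-close to a basis of the range of $P_\Gamma(x)$ whose degeneracy is controlled by $\theta$. So $e_\Gamma\le C_\theta r^{-2}\sum_i|P^\perp(x-q_i)|^2+C_\theta r^2$. By \eqref{e:mono} at the points $q_i$,
\[
r^{-m}\int_{B_{4r}(q_0)\cap\{d\ge\theta r\}}e_\Gamma\le C_\theta(\beta w+r^2).
\]
If $d=d(x)<\theta r$, let $q$ range over $\Gamma\cap B_d(y(x))$. Up to $O(d)$, the vectors $(x-q)/d$ range over $\vartheta(x)+(B_1\cap T_{y(x)}\Gamma)$. Thus
\[
\int_{\Gamma\cap B_d(y(x))}\frac{|P^\perp(x-q)|^2}{|x-q|^{m+2}}\,d\cH^{m-1}(q)\ge c\,\frac{e_\Gamma}d-Cd.
\]
Integrate in $x$, exchange the integrals, and use \eqref{e:mono} with $s\downarrow0$. This gives
\[
r^{-m}\int_{B_{4r}(q_0)\cap\{d<\theta r\}}e_\Gamma\le C\theta(w+r^2).
\]
By Lemma \ref{l:Wtilt}, $W(q_0,r)\le(C\theta+C_\theta\beta+C_\theta\sqrt r)\,w$. For small $\theta$, and then small $\beta$ and $r_0$, this is less than $w/2$. This contradicts $q_0\in Z$.
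\end{proof}

\subsection{Proof of Theorem \ref{t:decay}}
\textbf{Step 1. Decay of $W$.}
Start from a small ball $B_r(p)$, labeled by a number $w$ as in Lemma \ref{l:drop}. Cover $\Gamma\cap B_r(p)$ by balls of radius $\theta r/10$, centered at a maximal $\theta r/10$-separated subset. There are at most $C\theta^{1-m}$ of these children. Call a child \emph{good} if its tenfold enlargement misses $Z$. At most $C\theta^{2-m}$ children are not good. Label good children by $(1-\beta)w$ and the others by $w$. Each child satisfies the hypotheses of Lemma \ref{l:drop} with its label, so we can iterate.

Fix $\gamma>0$. The balls of generation $k$ have radius $r(\theta/10)^k$. At most $(2C)^k\theta^{-k(m-2+\gamma)}$ of them were reached by fewer than $\gamma k$ good steps. For small $\theta$, the points that lie in such balls for infinitely many $k$ form a set of dimension at most $m-2+2\gamma$. Any other $q\in\Gamma\cap B_r(p)$ satisfies
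\[
W\big(q,10r(\theta/10)^k\big)\le(1-\beta)^{\gamma k}w\qquad\text{for all large }k.
\]
Since $\gamma$ is arbitrary, outside a set of dimension at most $m-2$ we have $W(q,s)\le Cs^{2\delta}$, for some $C$ and $\delta\in(0,\frac12)$ depending on $q$.

\textbf{Step 2. Decay of the height.}
Let $q=0$ be a flat point with this property. Put $g(x)=\dist(x,\pi_q)^2/|x|^2$. Take $0\le\varphi\in C_c^\infty((\frac12,2))$ equal to $1$ on $[\frac34,\frac54]$, and let $f(s)=s^{-m}\int\varphi(|x|/s)g$. We test with $\varphi(|x|/s)g(x)x$. Since $x\cdot\nabla g=0$ and the boundary term is $O(s^{m+1})$,
\[
|sf'(s)|\le Cs^{-m-1}\int_{B_{2s}}|P^\perp x|+Cs\le C\sqrt{W(0,2s)}+Cs.
\]
As $f(0+)=0$, we get $f(s)\le Cs^\delta$. Suppose that $x\in\spt V$ has $|x|=s$ and $\dist(x,\pi_q)=\lambda s$, with $\lambda\ge Cs$. Then $B_{\lambda s/4}(x)$ misses $\Gamma$, and interior monotonicity gives $\lambda^{m+2}\le Cf(s)$. So $q$ is fast.\qed

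\section{Reference surfaces}\label{s:ref}

It remains to estimate the set of fast singular points near a fixed flat point $p$. Let $\nu$ be the conormal of the tangent cone at $p$, and fix a small $\theta_0(m,n,Q)>0$. By Theorem \ref{t:dec} we may shrink $U$ so that $\angle(\vartheta,\nu)\le\theta_0/10$ on $\spt V\setminus\Gamma$ and the tangent spaces of $\Gamma$ vary by at most $\theta_0/10$.

For $q\in\Gamma$ define
\[
\rho(x)^2:=|y(x)-q|^2+d(x)^2,\qquad\bB_r=\bB_r(q):=\{\rho<r\}.
\]
The function $\rho^2$ is smooth, $\rho^2-|x-q|^2$ vanishes to third order at $q$, and $\nabla\rho^2$ is tangent to $\Gamma$ along $\Gamma$. Below, $\kappa_0(m,n,Q)$ is a small constant and $J(m,n,Q)\ge4$ is the integer of Theorem \ref{t:import}.

\begin{definition}\label{d:ref}
Let $\sqrt r\le\kappa\le\kappa_0$. A \emph{$\kappa$-reference in $\bB_r$} is a connected smooth minimal $m$-manifold $M$, relatively closed in $\bB_r$ and with boundary $\Gamma\cap\bB_r$, such that
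\begin{itemize}
\item[(i)] $M$ is a graph over a subset of $\pi_p$, with slope at most $\theta_0$, and leaves $\Gamma$ on the side of $\nu$;
\item[(ii)] its second fundamental form satisfies $|\nabla^{j-1}\II|\le(\kappa/r)^j$ for $1\le j\le J$.
\end{itemize}
Let $\bp(x)$ be a point of $\overline M$ nearest to $x$, and put $z(x):=x-\bp(x)$. After a dilation which makes $r=1$, the \emph{height} of $M$ is the supremum of $|z|$ on $\spt V\cap\bB_1$. We say that $M$ is \emph{$h$-centered} if its height is at most $h$ and
\[
\Big|\int z\cdot\xi\Big|\le h^2\|\xi\|_{C^1}\qquad\text{for all }\xi\in C^1_c(\bB_1,\R^{m+n}).
\]
\end{definition}

If $M$ is $h$-centered, its restriction to a ball of comparable radius with center on $\Gamma$ is $Ch$-centered.

\begin{assumption}\label{a:ref}
$M$ is a $\kappa$-reference in a small ball, normalized so that $q=0$ and $r=1$. The number $\sigma>0$ is small, and the height of $M$ is at most $h\le\sigma^{C_0}$, where $C_0(m,n,Q)$ is large.
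\end{assumption}

Constants $C$, including those in the exponent of $\sigma^{-C}$, now depend only on $m,n,Q$ unless we say otherwise. We only use estimates at distance at least $c\sigma$ from $\partial\bB_1$. There the wedge condition implies that $\bp$ maps $\spt V\setminus\Gamma$ into $M\setminus\Gamma$, and that $z$ is normal to $M$. To differentiate $\bp$ near $\Gamma$, we extend $M$ smoothly across $\Gamma$.

Functions and fields on $M$ are tacitly composed with $\bp$. We let $P_M$ be the projection onto $T_{\bp(x)}M$ and $e_i$ an orthonormal basis of this space. We set
\[
e:=\tfrac12|P-P_M|^2=\sum_i|P^\perp e_i|^2,\qquad t:=\dist_M(\cdot,\Gamma),\qquad\ba:=\bp_\#\|V\|-Q\,\cH^m\llcorner M.
\]
Note that $|Pz|^2\le e|z|^2$.

\subsection{Area and tilt}
We quote \cite[Lemma 2.5 and Theorem 3.1]{O1}, which are restated in \cite[Section 3]{O2}. We specialize them to a minimal reference surface and fix the free exponent in their smallness condition to be $\frac19$.

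\begin{theorem}[\cite{O1}]\label{t:import}
Given $m,n,Q$ and a bound for the projected mass ratios, there are $J$, $C$, $\eta_0>0$ and a nondecreasing function $\varpi$, with
\begin{equation}\label{e:modulus}
\varpi(\eta)=O(|\log\eta|^{-K})\quad\text{as $\eta\downarrow0$, for every }K,
\end{equation}
such that the following holds. Let $M$ be a minimal graph of small slope with $|\nabla^{j-1}\II|\le1$ for $1\le j\le J$. Let $\cB_l$ denote small concentric geodesic balls in its interior. Let $V$ be a stationary integral varifold in a thin normal tube over the largest ball considered, with support away from the vertical boundary of the tube. Put $\be=\bp_\#(e\|V\|)$ and $\bh=\bp_\#(|z|^2\|V\|)$.
\begin{itemize}
\item[(i)] If $(\be+\bh)(\cB_{2l})\le\eta_0l^m$, there is an integer $Q'$ such that
\[
\big|\bp_\#\|V\|-Q'\cH^m\llcorner M\big|(\cB_l)\le C(\be+\bh)(\cB_{2l}).
\]
\item[(ii)] Suppose that $(|\ba|+\be+\bh)(\cB_{4l})\le\eta l^m$ with $\eta\le\eta_0$, and that $l+\sup|z|\le\eta^{1/9}$. Then
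\[
\int w\,d(2\ba-\be-C\bh)\le\eta\,\varpi(\eta)\,l^m
\]
for every $w$ supported in $\cB_l$ with $0\le w\le1$ and $\Lip w\le1/l$.
\end{itemize}
\end{theorem}

In \cite{O1}, $\varpi(e^{-T})=\exp\big(-\exp_{2Q}\sqrt{\log_{2Q}T}\big)$, where the subscripts denote iteration. We use only \eqref{e:modulus}, and we enlarge $\varpi$ so that $\varpi(\eta)\ge\eta^{1/4}$. Our error term will be
\[
\err:=\sigma^{-C}h^2\varpi(h).
\]

\begin{proposition}\label{p:basic}
Under Assumption \ref{a:ref} the following hold.
\begin{itemize}
\item[(a)] If $B_{2s}(x)\subset\bB_{1-\sigma}$, then
\[
s^2\int_{B_s(x)}e+s^m\sup_{B_s(x)\cap\spt V}|z|^2\le C\int_{B_{2s}(x)}|z|^2.
\]
\item[(b)] If $w$ is supported in $M\cap\overline\bB_{1-\sigma}$, with $0\le w\le1$ and $\Lip w\le1$, then
\[
\int w\,d|\ba|\le C\int w\,(e+|z|^2)+\err,\qquad2\int w\,d\ba\le\int w\,(e+C\kappa|z|^2)+\err.
\]
\item[(c)] Let $w$ be a function and $Y$ a tangent field on $M$, supported in $\overline\bB_{1-\sigma}$ and with $C^1$ norm at most $1$. Then
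\begin{align}
\int\big(we-z\cdot P^\perp\nabla w\big)&=O\Big(\kappa\int|w||z|^2+\err\Big),\label{e:outer}\\
\int\big(|z|^2\dv_MY-2z\cdot P^\perp Y\big)&=O(\err).\label{e:height}
\end{align}
If $Y$ is tangent to $\Gamma$ along $\Gamma$, then also
\begin{equation}\label{e:inner}
\int\dv_MY\,d\ba=\int\sum_ie_i\cdot P^\perp\nabla_{e_i}Y+O\Big(\kappa\int|Y|(e+|z|^2)+\err\Big).
\end{equation}
\end{itemize}
In particular $|\ba|(\bB_{1-\sigma})+\int_{\bB_{1-\sigma}}e\le\sigma^{-C}h^2$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Pointwise identities.}
Let $S_z$ be the shape operator, so that $S_zu\cdot v=\II(u,v)\cdot z$, and let $K=(\mathrm{Id}-S_z)^{-1}$ on $TM$. For an ambient vector $v$, with tangential and normal parts $v'$ and $v''$, we have $D\bp(v)=Kv'$, and the normal part of $Dz(v)$ is $v''$. Since $\tr S_z=0$,
\begin{equation}\label{e:divz}
\dv_Vz=e+O(\kappa|z|e+\kappa|z|^2).
\end{equation}
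For a tangent field $Y$, the derivative of $X=Y-S_zY$ in the direction $v$ is
\[
(\mathrm{Id}-S_z)\nabla_{Kv'}Y-(\nabla_{Kv'}S)_zY-S_{v''}Y+\II(Kv',X).
\]
The first term has trace $\dv_MY$. The second has trace $O(\kappa|z|^2|Y|)$, by the Codazzi equation and minimality. The last two form the off-diagonal blocks, and their symmetric part is $O(\kappa|z||Y|)$. The off-diagonal blocks of $P$ are $O(\sqrt e)$, and its diagonal blocks differ from those of $P_M$ by $O(e)$. Thus
\begin{equation}\label{e:divY}
\dv_V(Y-S_zY)=\dv_MY-\sum_ie_i\cdot P^\perp\nabla_{e_i}Y+O\big(\kappa|Y|(e+|z|^2)+|\nabla Y||z|e\big).
\end{equation}
More crudely, $\dv_VY=\dv_MY+O(\|Y\|_{C^1}(\sqrt e+|z|))$. The same formula holds for $\dv_V(KY)$.

\textbf{Step 2. Proof of (a).}
Compare \cite{BDF} for the interior case. Testing with $\chi^2z$ for a cut-off $\chi$, and using \eqref{e:divz}, gives the bound for $e$. Moreover $\dv_V\nabla|z|^2\ge-C|z|^2$, so the mean value inequality of \cite{MS} gives the bound for the supremum. Its proof is unaffected by $\Gamma$, because its test fields contain a factor $z$ or $|z|^2$ and are therefore admissible in \eqref{e:tangent}.

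\textbf{Step 3. A boundary estimate.}
We claim that
\begin{equation}\label{e:lip}
|z|\le\sigma^{-C}h\,t\qquad\text{on }\spt V\cap\bB_{1-\sigma/4}.
\end{equation}
This is clear where $t\ge c\sigma$. Near a point $q'\in\Gamma$, dilate by $C/\sigma$, so that the height becomes $h'\le Ch/\sigma$. On $\{|\bp-q'|<\frac1{4m}\}$ put
\[
b=t-2mt^2+|\bp-q'|^2,\qquad F=|z|+C_1|z|^2-C_2h'b.
\]
There $b\ge|\bp-q'|^2$ and $\Delta_Mb\le-m$. For large $C_2$ we have $F\le0$ on $\Gamma$ and at the points of $\spt V$ on the boundary of this region. Where $z\ne0$, \eqref{e:divz} gives $\dv_V\nabla|z|\ge-C(e+|z|)$. Hence
\[
\dv_V\nabla F\ge-C(e+|z|)+C_1(e-C|z|^2)+C_2h'\big(m-C\sqrt e-C|z|\big).
\]
This is positive if $C_1,C_2$ are large and $h'$ is small. By the maximum principle $F\le0$. Choosing $q'$ to be the point of $\Gamma$ nearest to $\bp(x)$ proves \eqref{e:lip}.

\textbf{Step 4. Proof of (b).}
We apply Theorem \ref{t:import} after multiplying all lengths by $\kappa$. The curvature hypothesis then holds, and in our present units $\bh$ is replaced by $\kappa^2\bh$.

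Put $l(x)=h^{1/4}t(x)$. Consider the balls $\cB_s(x)$ with $l(x)\le s\le t(x)/10$ and $\cB_{10s}(x)\subset\bB_{1-\sigma/2}$. Over them $|z|\ll s$ by \eqref{e:lip}, so their projected mass ratios are bounded. By (a) and \eqref{e:lip},
\[
(\be+\bh)(\cB_{2s}(x))\le\sigma^{-C}h^{3/2}s^m.
\]
So Theorem \ref{t:import}(i) assigns an integer to each of them. Balls of comparable radii with substantial overlap have the same integer, hence it is the same for all. It equals $Q$, as we see by applying \eqref{e:uniform} and the wedge condition to a ball near $0$ with $s=t(x)/10$.

Cover $M\cap\overline\bB_{1-\sigma}\setminus\Gamma$ by balls $\cB_{l_i}(x_i)$, $l_i=l(x_i)$, whose eightfold enlargements have bounded overlap. The function $w$ oscillates by at most $Ch^{1/4}$ on each enlargement. Summing (i) and using (a) gives the first inequality in (b).

For the second, put $\eta_i=\max\{h^2,\,l_i^{-m}(|\ba|+\be+\bh)(\cB_{4l_i}(x_i))\}$. Then
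\[
\eta_i\le h,\qquad l_i+\sup|z|\le\eta_i^{1/9},\qquad\sum_i\eta_il_i^m\le\sigma^{-C}h^2.
\]
Apply (ii) to a fixed multiple of $w\chi_i$, where $\chi_i$ is a subordinate partition of unity, and sum over $i$.

\textbf{Step 5. Proof of (c).}
Use the fields $wz$, $|z|^2Y$ and $Y-S_zY$ in \eqref{e:tangent}, together with Step 1. Here $Pz\cdot v=-z\cdot P^\perp v$ for $v$ tangent to $M$, and the cubic terms integrate to $O(\sigma^{-C}h^3)$ by (a). For \eqref{e:inner} we also use $\int_M\dv_MY\,d\cH^m=0$.
\end{proof}

\subsection{Centering}
We will use Schauder estimates up to $\Gamma$, on smooth domains obtained by rounding the corner of $M\cap\bB_s$ at scale $c\sigma$. By scaling, their constants are bounded by powers of $\sigma^{-1}$. In particular, any fixed number of derivatives of $M$ is bounded by $\sigma^{-C}$ on $\bB_{1-c\sigma}$.

\begin{lemma}\label{l:center}
Under Assumption \ref{a:ref} there is a minimal surface $M'$ in $\bB_{1-\sigma}$, with boundary $\Gamma$, which is $\sigma^{-C}h$-centered and is $\sigma^{-C}h$-close to $M$ in $C^{J+1}$.
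\end{lemma}

\begin{proof}
Let $\cJ$ be the Jacobi operator of $M$, so that $\cJ\zeta\cdot z=\Delta^\perp\zeta\cdot z+\tr(S_\zeta S_z)$ for a normal field $\zeta$. Computing as in Step 1 above, up to errors $O(\|\zeta\|_{C^2}(e+|z|^2))$ we have
\begin{align*}
\dv_V\zeta&=-\tr(S_\zeta S_z)+\sum_iPe_i\cdot\nabla^\perp_{e_i}\zeta,\\
\dv_V\Big(\sum_i(\nabla^\perp_{e_i}\zeta\cdot z)e_i\Big)&=\Delta^\perp\zeta\cdot z+\sum_iPe_i\cdot\nabla^\perp_{e_i}\zeta.
\end{align*}
If $\zeta$ vanishes on $\Gamma$ and outside $\bB_{1-\sigma/4}$, both fields are admissible in \eqref{e:tangent}. Subtraction gives
\begin{equation}\label{e:jacobi}
\Big|\int z\cdot\cJ\zeta\Big|\le\sigma^{-C}h^2\|\zeta\|_{C^2}.
\end{equation}

Let $\mathcal G$ be the Dirichlet Green operator of $\cJ$ on a smooth domain between $M\cap\bB_{1-\sigma/4}$ and $M\cap\bB_{1-\sigma/8}$. It exists because $\kappa$ is small. Let $\chi$ be a cut-off equal to $1$ on $\bB_{1-\sigma/2}$ and supported in $\bB_{1-\sigma/3}$. Define a normal field $u$ on $M\cap\bB_{1-2\sigma/3}$ by requiring
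\[
Q\int_Mu\cdot f\,d\cH^m=-\int z\cdot[\cJ,\chi]\,\mathcal Gf
\]
for all normal fields $f$ supported there. Only values of the Green kernel at points $c\sigma$ apart occur in this formula. Consequently $\cJ u=0$, $u=0$ on $\Gamma$, and any fixed number of derivatives of $u$ is bounded by $\sigma^{-C}h$. By \eqref{e:jacobi} with $\zeta=\chi\mathcal Gf$,
\begin{equation}\label{e:average}
\Big|\int z\cdot f-Q\int_Mu\cdot f\,d\cH^m\Big|\le\sigma^{-C}h^2\|f\|_{C^1}.
\end{equation}

The normal graph of $u$ has boundary $\Gamma$. Its mean curvature is $O(\sigma^{-C}h^2)$, with any fixed number of derivatives. Write it as a graph over $\pi_p$, and solve the minimal surface system with the same boundary values on a slightly smaller smooth domain. The slopes are small, so the linearized system is coercive. The contraction principle gives a solution $M'$ at distance $O(\sigma^{-C}h^2)$ from this graph in $C^{J+2}$.

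The displacement from $M'$ is $z'=z-u+O(\sigma^{-C}h^2)$. Given $\xi$, apply \eqref{e:average} to the normal part of $\xi|_M$. Together with the bound for $|\ba|$, this gives $|\int z'\cdot\xi|\le\sigma^{-C}h^2\|\xi\|_{C^1}$.
\end{proof}

\begin{lemma}\label{l:compare}
Suppose that $M$ and $M'$ both satisfy Assumption \ref{a:ref} and are $h$-centered. Then, over $M\cap\bB_{1-\sigma/2}$, the surface $M'$ is the normal graph of a field $u$ with $u|_\Gamma=0$ and $\|u\|_{C^2}\le\sigma^{-C}h^{3/2}$.
\end{lemma}

\begin{proof}
By the bound for $|\ba|$, the set $\bp(\spt V)$ fills $M\cap\bB_{1-\sigma/16}$ up to measure $\sigma^{-C}h^2$. Its points lie within $2h$ of $M'$. Both surfaces are graphs of small slope with boundary $\Gamma$. So, over a slightly smaller region, $M'$ is the normal graph of a field $u$ with $u|_\Gamma=0$ and $\|u\|_{L^2}\le\sigma^{-C}h$.

The difference of the two graphs over $\pi_p$ solves a linear elliptic system and vanishes on the projection of $\Gamma$. Thus $\|u\|_{C^2}\le\sigma^{-C}h$ on $\bB_{1-\sigma/4}$, and there $z-z'=u+O(\sigma^{-C}h^2)$. Use $\xi=\chi^2u$ in both centering conditions, with $\chi$ a cut-off equal to $1$ on $\bB_{1-\sigma/3}$. We obtain
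\[
Q\int_M\chi^2|u|^2\,d\cH^m\le\sigma^{-C}h^3.
\]
Another application of the elliptic estimate completes the proof.
\end{proof}

\section{Frequency function and monotonicity}\label{s:freq}

We now prove that, at a fast singular point, the displacement from a centered reference is asymptotically homogeneous of a finite degree larger than one.

\begin{theorem}\label{t:freq}
Let $q$ be a fast singular flat point. There is $N=N(q)\in(1,\infty)$ with the following property. For every small $r$ there is an $h(r)$-centered $\kappa(r)$-reference in $\bB_r(q)$, where $h(r)>0$ and $h(r),\kappa(r)\to0$, such that, in units in which $r=1$,
\begin{gather}
\liminf_{r\downarrow0}\ h(r)^{-2}\int_{B_{1/100}(q)}|z|^2>0,\label{e:nontrivial}\\
\lim_{r\downarrow0}\ h(r)^{-2}\int_{B_{1/5}(q)}\big|P^\perp P_M(x-q)+Nz\big|^2=0.\label{e:homog}
\end{gather}
\end{theorem}

\subsection{A differential inequality}
For a reference $M$ put $\mu=|\nabla_M\rho|^2$ and $Y=\mu^{-1}\rho\nabla_M\rho$. This field is $C^1$ and tangent to $\Gamma$ along $\Gamma$. In normalized units,
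\[
Y\cdot\nabla\rho=\rho,\qquad\nabla Y=\mathrm{Id}+O(\kappa),\qquad\mu=1+O(\kappa),\qquad\dv_M(\mu Y)=m+O(\kappa).
\]
Let $\phi(s)=(1-s^2)_+^3$ and $\psi(s)=-\phi'(s)/s=6(1-s^2)_+^2$, both evaluated at $s=\rho(\bp)/r$. Then $\nabla\phi=-r^{-2}\psi\mu Y$. Define
\begin{align*}
H(r)&=r^{-m}\int\psi\mu|z|^2,&A(r)&=2r^{2-m}\int\phi\,d\ba,\\
E(r)&=r^{2-m}\int\phi\,e,&G(r)&=-r^{-m}\int\psi\mu\,z\cdot P^\perp Y,\\
R(r)&=r^{-m}\int\psi\mu|P^\perp Y|^2,&\cD_\tau(r)&=r^{-m}\int\psi\mu|P^\perp Y+\tau z|^2.
\end{align*}
All these quantities scale like the square of a length. The \emph{frequency} is $A/H$. We write $H(M,r)$ and $A(M,r)$ when the reference varies. Observe that
\begin{equation}\label{e:CS}
\cD_\tau=R-2\tau G+\tau^2H,\qquad|G-\tau H|\le\sqrt{H\cD_\tau}.
\end{equation}
It is convenient to write the monotonicity in the linear form of Weiss \cite{W}.

\begin{proposition}\label{p:weiss}
Under Assumption \ref{a:ref}, for $\frac14\le r\le1-\sigma$ and every $\tau\ge1$,
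\begin{align}
r\frac d{dr}\frac{A-\tau H}{r^{2\tau}}&\ge\frac{\cD_\tau-C\tau(\kappa H+\err)}{r^{2\tau}},\label{e:weiss}\\
|rH'-2H|&\le2\sqrt{H\cD_1}+C(\kappa H+\err).\label{e:Hprime}
\end{align}
The constant $C$ does not depend on $\tau$.
\end{proposition}

\begin{proof}
Use \eqref{e:outer} with $\phi$, \eqref{e:height} with $\psi\mu Y$, and \eqref{e:inner} with $\phi Y$. In the last case $\dv_M(\phi Y)=m\phi+s\phi'+O(\kappa\phi)$, and we bound $\int\phi\,d|\ba|$ by Proposition \ref{p:basic}(b). This gives
\begin{gather*}
E=G+O(\kappa H+\err),\qquad rH'=2G+O(\kappa H+\err),\\
rA'=2(A-E)+2R+O(\kappa E+\kappa H+\err).
\end{gather*}
With \eqref{e:CS}, the second identity proves \eqref{e:Hprime}. Combining the three identities,
\[
r(A-\tau H)'-2\tau(A-\tau H)=2\cD_\tau+2(\tau-1)(E-A)+O\big(\kappa E+\tau(\kappa H+\err)\big).
\]
Proposition \ref{p:basic}(b) gives $E-A\ge-C(\kappa H+\err)$. By \eqref{e:CS}, $E\le\cD_\tau+C\tau H+C\err$. For small $\kappa_0$ we can absorb $C\kappa\cD_\tau$, and \eqref{e:weiss} follows.
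\end{proof}

\begin{lemma}\label{l:jump}
In the situation of Lemma \ref{l:compare}, for $\frac14\le r\le1-\sigma$,
\[
|H(M,r)-H(M',r)|+|A(M,r)-A(M',r)|\le\sigma^{-C}h^{5/2}.
\]
\end{lemma}

\begin{proof}
The displacements and the weights differ by $O(\sigma^{-C}h^{3/2})$, which proves the bound for $H$. Let $g=\phi(\rho\circ\bp/r)$, let $g'$ be the corresponding function for $M'$, and put $f=g-g'$. Then $\|f\|_{C^1}\le\sigma^{-C}h^{3/2}$. Up to the factor $2r^{2-m}$, the difference of the two values of $A$ is
\[
\int(f-f\circ\bp)+\int f\,d\ba+Q\Big(\int_{M'}g'\,d\cH^m-\int_Mg'\,d\cH^m\Big).
\]
The first term is at most $Ch\|f\|_{C^1}$, and the second at most $\sigma^{-C}h^2\|f\|_{C^0}$. For the third, write $M$ as a normal graph over $M'$. As $M'$ is minimal, the area element is $1+O(\|u\|_{C^1}^2)$. So this term is $O(\sigma^{-C}h^3)$.
\end{proof}

\subsection{Proof of Theorem \ref{t:freq}}
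\textbf{Step 1. The optimal height.}
Choose $\delta\in(0,\frac12)$ such that \eqref{e:fast} holds with $2\delta$, and put $\alpha=\delta/(2J)$. Call a reference in $\bB_s=\bB_s(q)$ \emph{admissible} if it is an $s^\alpha$-reference. Let $\fh(s)$ be the infimum of the heights of admissible references in $\bB_s$. For small $s$,
\begin{equation}\label{e:opt}
0<\fh(s)\le s^\delta,\qquad\fh(s')\le C\frac s{s'}\fh(s)\quad\text{if }s'\le s.
\end{equation}
Indeed, after rescaling by $s$, $\Gamma$ is smoothly $O(s)$-close to its tangent space. The implicit function theorem gives a minimal surface with boundary $\Gamma$ which is $O(s)$-close to the tangent half-plane of $V$. Together with \eqref{e:fast}, this proves the upper bound. The last inequality follows by restriction. If $\fh(s)=0$, the Arzel\`a--Ascoli theorem places $\spt V\cap\bB_s$ in a single minimal graph with boundary $\Gamma$. Elliptic regularity and the constancy theorem would then make $q$ regular.

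Suppose that $\fh(s)$ is less than a sufficiently large power of $\sigma$. Apply Lemma \ref{l:center} to an admissible reference of height at most $2\fh(s)$. We get a surface $M(s,\sigma)$ in $\bB_{(1-\sigma)s}$ which is $\sigma^{-C}\fh(s)$-centered.

This surface is again admissible. In units of $s$, shrinking the ball increases the permitted curvature bounds by at least $c\sigma s^{\delta/2}$. The correction has size
\[
\sigma^{-C}\fh(s)\le\sigma^{-C}\fh(s)^{1/2}s^{\delta/2}\ll\sigma s^{\delta/2}.
\]
The slope condition holds because the surface approaches the tangent half-plane of $V$ in $C^1$ as $s\downarrow0$.

For these surfaces, admissibility and Proposition \ref{p:basic}(a) give
\begin{equation}\label{e:lower}
\fh((1-\sigma')r)^2\le(\sigma')^{-C}r^{-2}H(M,r)
\end{equation}
at the radii $r$ of Proposition \ref{p:weiss}, for small $\sigma'\ge\sigma/2$.

\textbf{Step 2. A starting scale.}
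There are arbitrarily small $s$ such that
\begin{equation}\label{e:start}
\fh((1-3\sigma_*)s)\ge\tfrac12\fh(s),\qquad\text{where }\ell:=|\log\fh(s)|,\quad\sigma_*:=\ell^{-2}.
\end{equation}
Otherwise we could iterate $s\mapsto(1-3\sigma_*)s$, at least halving $\fh$ at each step. The corresponding values of $\sigma_*$ would be summable, so the radii would converge to some $s_\infty>0$. By \eqref{e:opt} we would have $\fh(s_\infty)=0$, which is impossible.

Fix such an $s$, so small that the inequalities below hold; recall that $\ell\to\infty$ as $s\downarrow0$. Let $M_0=M(s,\sigma_*)$. Consider the radii $r$ between $(1-\frac52\sigma_*)s$ and $(1-2\sigma_*)s$. By \eqref{e:lower}, \eqref{e:start} and Proposition \ref{p:basic},
\begin{equation}\label{e:initial}
H(M_0,r)\ge\ell^{-C}s^2\fh(s)^2,\qquad|A(M_0,r)|\le\ell^Cs^2\fh(s)^2.
\end{equation}
Let $\Lambda$ be a fixed large power of $\ell$, so that the frequency at these radii is at most $\Lambda/2$. Put
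\[
\sigma=\Lambda^{-2},\qquad s_j=(1-3\sigma)^j(1-2\sigma_*)s,\qquad r_j=(1-2\sigma)s_j,\qquad h_j=\fh(s_j).
\]
The two upper bounds in \eqref{e:opt} imply $h_j^{1+\delta/2}\le C(\fh(s)s_j/s)^{\delta/2}$. Hence
\begin{equation}\label{e:log}
|\log h_j|\ge c(\delta)(\ell+\sigma j).
\end{equation}
Since $\sigma^{-1}$ is a fixed power of $\ell$, all the requirements that $h_j$ be less than a power of $\sigma$ hold simultaneously. For $j\ge1$ let $M_j=M(s_j,\sigma)$. For $j\ge0$ set
\[
H_j=H(M_j,r_j),\qquad A_j=A(M_j,r_j),\qquad I_j=\max\{1,A_j/H_j\}.
\]
Every $M_j$ is $\sigma^{-C}h_j$-centered. By \eqref{e:modulus} and \eqref{e:log}, the numbers
\[
\eta_j:=C\sigma s_j^\alpha+\sigma^{-C}\varpi(\sigma^{-C}h_j)
\]
satisfy $\sum_j\eta_j\le C_\delta s^\alpha+C_{\delta,K}\,\sigma^{-C}\ell^{1-K}$ for every $K>1$. We fix $K$ large and then $s$ small, so that this sum is as small as we need.

\textbf{Step 3. Propagation.}
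We prove by induction that, for a suitable $C_3(m,n,Q)$,
\begin{equation}\label{e:ind}
I_j\le\Lambda,\qquad s_j^2h_j^2\le\sigma^{-C_3}H_j.
\end{equation}
For $j=0$ this follows from \eqref{e:initial}. Assume it for all indices up to $j$. Work with $M_j$, in units in which $s_j=1$. By \eqref{e:ind}, both $\err$ and the error in Lemma \ref{l:jump} are at most $c\eta_jH_j$, if the constants in $\eta_j$ are chosen large in terms of $C_3$.

On $[r_j/2,r_j]$ we have $H\le CH_j$. Proposition \ref{p:basic}(a),(b) gives $|A(r_j/2)|\le CH_j$. Integrating \eqref{e:weiss} with $\tau=1$, we find
\begin{equation}\label{e:tauone}
A_j\ge-CH_j,\qquad\int_{r_j/2}^{r_j}\cD_1\,dr\le C\Lambda H_j.
\end{equation}
By \eqref{e:Hprime} and the Cauchy--Schwarz inequality, $H$ changes by at most $C\sqrt{\sigma\Lambda}\,H_j$ between $r_{j+1}$ and $r_j$. Now apply Lemma \ref{l:jump} to $M_j$ and $M_{j+1}$ in $\bB_{(1-\sigma)s_{j+1}}$. Since $\sigma\Lambda$ is small,
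\begin{equation}\label{e:doubling}
H_{j+1}\ge\tfrac14H_j.
\end{equation}
As $s_{j+1}\le(1-\sigma)r_j$, \eqref{e:lower} gives $s_{j+1}^2h_{j+1}^2\le\sigma^{-C}H_j\le4\sigma^{-C}H_{j+1}$. This exponent does not depend on $C_3$, so the second part of \eqref{e:ind} holds for $j+1$ if $C_3$ is large.

Next integrate \eqref{e:weiss} from $r_{j+1}$ to $r_j$, and use Lemma \ref{l:jump} again. For $1\le\tau\le\Lambda$ the ratio $(r_j/r_{j+1})^{2\tau}$ is at most $2$, so
\begin{equation}\label{e:step}
\frac{A_{j+1}-\tau H_{j+1}}{r_{j+1}^{2\tau}}\le\frac{A_j-\tau H_j+\tau\eta_jH_j}{r_j^{2\tau}}.
\end{equation}
With $\tau=I_j$, this and \eqref{e:doubling} give $I_{j+1}\le(1+4\eta_j)I_j$. Since $I_0\le\Lambda/2$ and $\sum_i\eta_i$ is small, $I_{j+1}\le\Lambda$. This closes the induction. The same inequality shows that $I_j$ converges to some $N\in[1,\Lambda]$.

\textbf{Step 4. The limit is larger than one.}
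From now on constants may depend on $q$, and in particular on $\sigma$. Put $\tau=1+\delta/2$ and $F_j=r_j^{-2\tau}H_j$. By \eqref{e:opt}, $F_j\le Cr_j^\delta\to0$. By \eqref{e:ind} and \eqref{e:tauone}, also $r_j^{-2\tau}A_j\to0$. There are infinitely many $j$ with $F_j=\max_{i\ge j}F_i$. For such $j$, summing \eqref{e:step} from $j$ to infinity gives
\[
(A_j/H_j-\tau)F_j\ge-\tau F_j\sum_{i\ge j}\eta_i.
\]
Hence $N\ge1+\delta/2$, and therefore $A_j/H_j\to N$.

\textbf{Step 5. Conclusion.}
By \eqref{e:opt}, \eqref{e:ind} and \eqref{e:doubling}, $H_j$ is comparable to $s_j^2h_j^2$ and $h_{j+1}$ is comparable to $h_j$. So $\fh$ takes comparable values at comparable small radii.

Given $r\in(r_{j+1},r_j]$, take the reference $M_j\cap\bB_r$. It is $h(r)$-centered with $h(r)=Ch_j$. The supremum of $|z|$ on $\bB_{r/400}\cap\spt V$ is at least $cr\,\fh(r/400)\ge cr\,h(r)$. Proposition \ref{p:basic}(a) then gives \eqref{e:nontrivial}.

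Choose $i>j$ with $0.45\,r\le r_i\le0.5\,r$. By Lemma \ref{l:jump}, applied to $M_j$ and $M_i$, the frequency of $M_j$ tends to $N$ at $r_i$ as well as at $r_j$. In units in which $r=1$, \eqref{e:weiss} with $\tau=N$ gives
\[
\int_{r_i}^{r_j}\cD_N(s)\,ds=o(h(r)^2).
\]
For these radii the weight $\psi\mu$ is bounded below on $B_{1/5}$. Finally, $Y-P_M(x-q)$ is tangent to $M$ and is $O(\kappa(r))$. Its image under $P^\perp$ is therefore $O(\kappa(r)\sqrt e)$, which is $o(h(r))$ in $L^2$. This proves \eqref{e:homog}.\qed

\section{Dimension estimate and conclusion}\label{s:end}

We complete the proof of Theorem \ref{t:flat}. By Theorem \ref{t:decay}, it suffices to consider fast singular flat points. For $k\in\mathbb N$, let $S_k$ be the set of those with $1+\frac1k\le N(q)\le k$ for which the lower limit in \eqref{e:nontrivial} exceeds $\frac1k$. We show that $\dim S_k\le m-2$.

Fix $\theta\in(0,1)$, and let $\beta>0$ be small in terms of $k$ and $\theta$. The set $S_k$ is a countable union of sets $S$ with the following properties, for some $r_0=r_0(S)>0$:
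\begin{itemize}
\item $N$ oscillates by at most $\beta$ on $S$;
\item for $q\in S$ and $r<r_0$, the reference of Theorem \ref{t:freq} has $h(r),\kappa(r)\le\beta^2$;
\item for the same $q$ and $r$, the expression in \eqref{e:nontrivial} is at least $\frac1k$ and the expression in \eqref{e:homog} is at most $\beta^2$.
\end{itemize}

\begin{lemma}\label{l:split}
For $q\in S$ and $r<r_0$, the set $S\cap B_{r/100}(q)$ lies within distance $\theta r/100$ of an affine $(m-2)$-plane.
\end{lemma}

\begin{proof}
Normalize $r=1$. If the claim fails, there are $q_0,\dots,q_{m-1}\in S\cap B_{1/100}(q)$ spanning a simplex of volume at least $c(\theta)$. Relabel them so that the number $h$ given by Theorem \ref{t:freq} is largest at $q_0$. Let $M$ be the reference of $q_0$ and $N=N(q_0)$. By Lemma \ref{l:compare}, applied in $\bB_{1/2}(q_0)$ with a fixed $\sigma$, the other references are $O(h^{3/2})$-close to $M$ in $C^2$ on $B_{1/4}(q_0)$.

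Constants may now depend on $k$ and $\theta$. Write $f\approx g$ if $f-g$ has norm at most $C\beta h$ in $L^2(\|V\|\llcorner B_{1/10}(q_0))$. The norms of $z$ and $\sqrt e$ in this space are $O(h)$. From \eqref{e:homog},
\[
P^\perp P_M(x-q_i)\approx-Nz\qquad(0\le i\le m-1).
\]
Subtracting, we get $P^\perp P_M(q_i-q_0)\approx0$.

The vectors $P_M(q_i-q_0)$, $i\ge1$, are $O(\beta)$-close to a uniformly nondegenerate basis of the orthogonal complement of $\nabla t$ in $TM$. Hence $P^\perp v\approx(v\cdot\nabla t)P^\perp\nabla t$ for every bounded field $v$ tangent to $M$. For $v=P_M(x-q_0)$ we have $v\cdot\nabla t=t+O(\beta)$, so $tP^\perp\nabla t\approx-Nz$. Consequently
\begin{equation}\label{e:oneD}
tP^\perp v\approx-N(v\cdot\nabla t)\,z\qquad\text{for every bounded field $v$ tangent to }M.
\end{equation}

Let $\chi\ge0$ be a cut-off on $M$, equal to $1$ on $B_{1/50}(q_0)$ and supported in $B_{1/20}(q_0)$. Put
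\[
a=\int\chi|z|^2,\qquad b=\int t\,(\nabla\chi\cdot\nabla t)|z|^2.
\]
Applying \eqref{e:oneD} to an orthonormal frame gives $\int\chi t^2e=N^2a+O(\beta h^2)$. Now use \eqref{e:outer} with $w=\chi t^2$ and \eqref{e:height} with $Y=\chi t\nabla t$. By \eqref{e:oneD} they become
\[
N^2a+N(2a+b)=O(\beta h^2),\qquad a+b+2Na=O(\beta h^2).
\]
Eliminating $b$, we obtain $N(N-1)a\le C\beta h^2$. But $N-1\ge\frac1k$ and $a\ge h^2/k$. This is a contradiction for small $\beta$.
\end{proof}

By Lemma \ref{l:split}, each set $S\cap B_s(q)$, with $q\in S$ and $s$ small, is covered by $C(m,n)\theta^{2-m}$ balls of radius $\theta s$ centered in $S$. Iteration gives
\[
\dim S\le m-2+\frac{\log C(m,n)}{|\log\theta|}.
\]
The same bound holds for $S_k$. Letting $\theta\downarrow0$, we obtain $\dim S_k\le m-2$. This proves Theorem \ref{t:flat}, and with it Theorems \ref{t:main}, \ref{t:currents} and \ref{t:general}.\qed

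\end{document}
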